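\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\cR{\mathcal{R}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Cremer Julia sets of prescribed computational complexity.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Cremer Julia sets which defeat every algorithm at every sufficiently fine resolution, Cremer Julia sets which are computable in polynomial time, and a hierarchy of examples in between.
\end{abstract}

\section{Introduction.}
To draw the Julia set of the quadratic polynomial
$$P_\theta(z)=e^{2\pi i\theta}z+z^2,\qquad \theta\in\mathbb R,$$
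one has to decide which pixels of the screen lie close to it. The usual test iterates the center of a pixel and waits for the orbit to escape. When the origin is a Cremer point the wait can be enormous, since orbits are trapped again and again near cycles which are almost parabolic.

A slow test does not make the problem hard. Parabolic Julia sets \cite{Br} and the Feigenbaum Julia set \cite{DY16} also trap orbits for a long time, yet they are computable in polynomial time. On the other hand, some Siegel Julia sets \cite{BBY06} and some real quadratic Julia sets \cite{RY} have arbitrarily high complexity. Cremer Julia sets are always computable \cite{BBY07}, and Dudko and Yampolsky \cite{DY19} posed two questions about them:
\begin{itemize}
\item[(I)] Can a Cremer Julia set be computed in polynomial time?
\item[(II)] Can a Cremer Julia set be hard for all algorithms?
\end{itemize}
They answered the second one. Given a time bound $t(n)$, they showed that for a dense $G_\delta$ set of parameters every algorithm fails to meet this bound along some sequence of resolutions $2^{-n_i}$. Their argument does not control how sparse this sequence is, and it gives no upper bound. To our knowledge, the first question has remained open.

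We strengthen the lower bound and answer the first question:

\medskip\noindent
{\sl Every interval contains Cremer parameters for which each algorithm needs more than $t(n)$ steps for all large $n$. For time-constructible $t$, some of these Julia sets can be computed in $t(Cn)^C$ steps. In particular, poly-time Cremer Julia sets exist.}

\medskip\noindent
The paper is organized as follows. After the definitions in \S\ref{sec:cremer} and \S\ref{sec:comput}, we state the results in \S\ref{sec:result}. In \S\ref{sec:ren} we collect the facts about renormalization which we use, and in \S\ref{sec:towers} we study its parabolic limits. The upper bound is proved in \S\ref{sec:upper} and the main theorem in \S\ref{sec:lower}.

\subsection{Cremer quadratic Julia sets}\label{sec:cremer}
Let $K_\theta$ be the set of points with bounded $P_\theta$-orbits, and let $J_\theta=\partial K_\theta$. The set $K_\theta$ is connected and lies in $\{|z|\le2\}$. An irrational $\theta$ is a \emph{Cremer parameter} if $P_\theta$ is not linearizable at $0$. In this case $J_\theta=K_\theta$. By a theorem of Yoccoz \cite{Yo}, $\theta$ is Cremer if the denominators $q_j$ of its convergents satisfy
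\begin{equation}\label{brjuno}
\sum q_j^{-1}\log q_{j+1}=\infty .
\end{equation}

Write a rational number in $[0,1)$ as a continued fraction $p/q=[c_1,\dots,c_s]$ with $s$ even, and let $q'$ be the denominator of the preceding convergent ($q'=0$ if $s=0$). Denote by $\cH_N(p/q)$ the set of irrationals
$$\theta=[c_1,\dots,c_s,a_1,a_2,\dots],\qquad a_j\ge N\text{ for all }j.$$
For $p/q=0$ these are the numbers of \emph{high type}. For $\theta\in\cH_N(p/q)$ put
$$\alpha_k=[a_{k+1},a_{k+2},\dots]\quad(k\ge1),\qquad \alpha_0=q^2\Big(\theta-\frac pq\Big)=\frac1{a_1+\alpha_1+q'/q}.$$

\subsection{Preliminaries on computability}\label{sec:comput}
We use the model of \cite{BY,DY19}. A \emph{pixel of resolution $n$} is a point $z\in2^{-n-2}(\Z+i\Z)$ with $|z|\le3$. For a set $X\subset\{|z|\le 2\}$, the correct answer at $z$ is $1$ if $d(z,X)\le2^{-n-2}$ and $0$ if $d(z,X)\ge2^{-n-1}$. In the remaining case both answers are correct. A Turing machine (TM) \emph{computes $X$ at resolution $n$ in time $T$} if it gives a correct answer within $T$ steps at every pixel of resolution $n$.

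An \emph{oracle} for $\theta$ is a function $\phi:\N\to\mathbb Q$ with $|\phi(m)-\theta|<2^{-m}$. Reading $\phi(m)$ costs $m$ steps. A function $t$ is \emph{time-constructible} if $t(n)$ can be computed in $O(t(n))$ steps.

\subsection{The main results}\label{sec:result}
\begin{Th}\label{main}
For every function $t:\N\to\N$ and every open interval $I\subset(0,1)$ there is a set $S_t\subset I$ of Cremer parameters, of the cardinality of the continuum, with the following property. Each $\theta\in S_t$ has an oracle $\phi$ such that every oracle TM $M^\phi$, for \emph{all} sufficiently large $n$, fails to compute $J_\theta$ at resolution $n$ in time $t(n)$. Moreover:
\begin{itemize}
\item[$1)$] if $t$ is computable, then $S_t$ can be chosen to contain a parameter $\theta$ whose oracle $\phi$ is computable in polynomial time;
\item[$2)$] if $t$ is non-decreasing and time-constructible, and $t(n)\ge n$, then for this $\theta$ a TM without an oracle computes $J_\theta$ in time $t(Cn)^C$ for all large $n$. The constant $C$ is independent of $n$.
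\end{itemize}
\end{Th}

For instance, for $t(n)=n^{\log n}$, $2^{\sqrt n}$ or $2^n$ we obtain a Cremer Julia set whose complexity lies between $t(n)$ and a power of $t(n)$ for all large $n$, and whose parameter is poly-time computable.

Unlike in \cite{DY19}, one cannot ask for a residual set of parameters. Indeed, the algorithm of \cite{BBY07} is a single machine which works for all Cremer parameters. Let it round the values of its oracle to dyadic rationals. By K\"onig's lemma, its running time at a fixed resolution is then bounded near any given Cremer parameter. If $t$ eventually exceeds these bounds for each parameter in a countable dense set, then for a generic $\theta$ this machine meets the bound $t(n)$ infinitely often.

The upper bound comes from the following statement, which covers Siegel parameters as well.

\begin{Th}\label{upper}
For every $p/q$ there are $N$, $C$ and a TM which, for every $\theta\in\cH_N(p/q)$, computes $K_\theta$ at resolution $n$ in time $Cn^C$, given $2^{-Cn^2}$-approximations of $\alpha_0,\dots,\alpha_{Cn}$.
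\end{Th}

\begin{Co}
Cremer parameters with poly-time computable Julia sets are dense. For all large $N$, the number $\theta=[a_1,a_2,\dots]$ with $a_1=N$ and $a_{j+1}=2^{q_j}$ is one of them.
\end{Co}
\noindent Indeed, this $\theta$ satisfies \eqref{brjuno}. The numbers $\min(a_j,2^m)$, and hence the required approximations, are computable in time polynomial in $j$ and $m$. The same recursion can be started after any $c_1,\dots,c_s$.

We do not prove Theorem \ref{upper} for all rotation numbers, our constants are not explicit, and we make no claim that the algorithm is practical.

Several ideas come from earlier work. The acceleration of orbits by long iterates and by renormalization is used in \cite{Br,DY16}. Towers, and the expansion of the hyperbolic metric in them, go back to Epstein \cite{Ep} and McMullen \cite{Mc}; see \cite{Che} for the near-parabolic setting. Hiding the Lavaurs phase from the oracle, and detecting it with an external ray, is the idea of \cite{DY19}. Diagonalization at almost all inputs goes back to Rabin \cite{Ra}.

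\section{Near-parabolic renormalization}\label{sec:ren}
From now on $p/q$ is fixed. The letters $C,c$ denote positive constants which depend only on $p/q$, and $\asymp$ means equality up to such constants. We increase $N$ finitely many times without comment.

\subsection{Fatou coordinates}
The facts in this subsection belong to the theory of Douady, Lavaurs and Shishikura; see \cite{Do,Sh00} and, for $q>1$, \cite[\S7]{Sh98}. Let $f$ be either a quadratic polynomial close to $P_{p/q}$ or a map of the class $\cF$ defined below. \emph{In the second case read $p/q$ as $0/1$.} Suppose that $f'(0)=\exp 2\pi i(p/q+\alpha/q^2)$ with a small $\alpha\ge0$.

Put $Y(z)=zf(z)\cdots f^{q-1}(z)$. The fixed points of $f^q$ near $0$ are $0$ and one cycle of $f$, on which $Y$ takes a single value $\sigma$. Hence
$$Y\circ f^q=Y\big(1+(Y-\sigma)u\big),\qquad \sigma u(0)=1-e^{2\pi i\alpha},\qquad |f^q(z)-z|\asymp|z||Y-\sigma|,$$
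where $u$ is holomorphic and $|u|\asymp1$ near $0$. On the strips $\Sigma^\pm=\{R<\pm\Re\xi<1/\alpha-R\}$ define univalent maps $\tau^\pm$ by
\begin{equation}\label{tau}
Y(\tau^\pm(\xi))=\frac{\sigma}{1-e^{-2\pi i\alpha\xi}},\qquad \tau^-(\xi)=\tau^+(\xi+1/\alpha).
\end{equation}
The branch $\tau^+$ is chosen continuously in $f$, and for $\alpha=0$ all formulas are understood as limits. The sets $\tau^+(\Sigma^+)$ and $\tau^-(\Sigma^-)$ are the \emph{incoming} and the \emph{outgoing petals}. They coincide when $\alpha>0$. In the coordinate $\xi$ the map $f^q$ becomes
\begin{equation}\label{F}
F(\xi)=\xi+\frac1{2\pi i\alpha}\log\Big(1-\frac{\sigma u}{1+Yu}\Big)=\xi+1+O(|\tau^\pm(\xi)|).
\end{equation}
Fix a large $R\ge2000$. There are univalent \emph{Fatou coordinates} $L^\pm$, defined even on the strips with $R/2$ in place of $R$, such that
$$L^\pm\circ F=L^\pm+1,\qquad |(L^\pm)'-1|<1/10 .$$
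Put $v=-4/27$, $E(\zeta)=v\,\overline{e^{2\pi i\zeta}}$ and
$$D^\pm=E\circ L^\pm\circ(\tau^\pm)^{-1}.$$
The map $D^\pm$ sends its petal onto $\C^*$, and its fibers are orbit segments of $f^q$. We normalize $D^+$ to equal $v$ on the critical orbit, and take $D^-=D^+$ when $\alpha>0$.

Given $w\in\C^*$, take a $D^-$-preimage $\tau^-(\xi)$ with bounded $\Re\xi$, and iterate it until it reaches a point $\tau^+(\xi')$ with bounded $\Re\xi'$. This defines the map
\begin{equation}\label{ren}
D^+\circ f^j\circ(D^-)^{-1},
\end{equation}
which extends univalently to fixed neighborhoods of $0$ and $\infty$. Near $0$ it is the \emph{renormalization} $\cR f$, and near $\infty$ it is the \emph{lower horn map}. When $\alpha=0$ we normalize $D^-$ by $(\cR f)'(0)=1$. All these objects depend continuously on $f$ and on the multiplier of $\cR f$. This includes convergence on compact sets as $\alpha\to0$, with locally constant $j$ in \eqref{ren}.

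\subsection{Invariant classes}
The next theorem is contained in Main Theorems 1--3 and Corollary 4.1 of \cite{IS}. See also \cite{BC,Che} for part 1) and \cite{LY} for the fixed point.

\begin{Th}[Inou--Shishikura]\label{IS}
There are Jordan domains $V\Subset V''$, containing $0$ and $-1/3$ but not $-1$, with the following properties. Let $\cF$ be the compact class of maps $f$ such that $f(\varphi(z))=z(1+z)^2$, where $\varphi$ is univalent on $V''$, $\varphi(0)=0$ and $|\varphi'(0)|=1$.
\begin{itemize}
\item[$1)$] If $f\in\cF$ and $f'(0)=e^{2\pi i\alpha}$ with $\alpha\ge0$ small, then $f''(0)\ne0$, the critical orbit enters the incoming petal, and $\cR f$ extends by \eqref{ren} to a map in $\cF$. All the orbits involved stay in $\varphi(V)$.
\item[$2)$] On the set of $f\in\cF$ with $f'(0)=1$, the iterates $\cR^kf$ converge uniformly to a fixed point $g_*$ of $\cR$.
\end{itemize}
\end{Th}
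\noindent We take $V''$ slightly smaller than the large domain of \cite{IS}, and fix a smooth Jordan domain $V'$ with $V\Subset V'\Subset V''$.

Put $g_0=P_{p/q}$ and $g_k=\cR^kg_0$. The immediate parabolic basin of $g_0$ contains a single critical point, which is simple. Therefore the maps $g_k$, $k\ge 1$, have the universal covering structure described in \cite[\S\S5, 7]{Sh98}, \cite{LY}, \cite[\S1]{Cht} and \cite[\S4]{IS}:

\begin{Th}\label{full}
For $k\ge1$ and for $k=*$, the map $g_k$ belongs to $\cF$ and extends to a simply connected domain $W_k\subset\C$. The extension $g_k:W_k\setminus\{0\}\to\C^*$ is a branched covering of infinite degree, with simple critical points and the single critical value $v$. It is given everywhere by \eqref{ren}, applied to the extended map $g_{k-1}$ (to $g_*$ if $k=*$). Finally, $g_k\to g_*$ uniformly on compact subsets of $W_*$.
\end{Th}

Let $U_k\Subset U_k'$ be the images of $V\Subset V'$ under the map $\varphi$ of $g_k$. For $\theta\in\cH_N(p/q)$ put $f_0=P_\theta$ and $f_{k+1}=\cR f_k$. Then $f_k'(0)=e^{2\pi i\alpha_k}$ for $k\ge1$. We write $D_k^\pm$ for the maps $D^\pm$ of $f_k$ or $g_k$, and $h_{k+1}$ for the lower horn map.

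\begin{Lm}\label{close}
For large $N$, all $f_k$ with $k\ge1$ are defined and belong to $\cF$. As $N\to\infty$, the distance between $f_k$ and $g_k$ tends to $0$, uniformly in $k$ and $\theta$.
\end{Lm}
\begin{proof}
The map $f_1$ has the critical value $v$ and tends to $g_1$ on compact subsets of $W_1$. So $f_1\in\cF$, and Theorem \ref{IS} applies to all further steps. Choose $l$ so that $\cR^l$ takes every map of $\cF$ with multiplier $1$ close to $g_*$. For $k>l$ the map $f_{k-l}$ is close to such a map. By uniform continuity $f_k$ is close to $g_*$, and so is $g_k$. For $k\le l$ use continuity.
\end{proof}

\subsection{Words}
We call the dynamical plane of $f_k$ the \emph{level $k$}. Level $0$ is $\C$ with the Euclidean metric. Level $k\ge1$ is $\C^*$ with the \emph{flat coordinate} $\zeta=E^{-1}(w)$. For a holomorphic or antiholomorphic map $T$ between levels, $|T'|$ is the norm of the derivative in these coordinates.

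A \emph{move} is one of the maps $f_0$, $f_k|_{U_k'}$, $D_k^\pm$, or a local inverse of one of them at a non-critical point. A \emph{word} is a finite composition of moves. It is \emph{regular} at a point if its derivative there is not zero. The same definitions apply to the tower $\cT=(g_k)_{k\ge0}$ and to the tower $\cT_*$ which has the map $g_*$ at every level $k\in\Z$.

Differentiating \eqref{tau}, we get
\begin{equation}\label{der}
|(D_0^\pm)'(z)|\asymp|f_0^q(z)-z|^{-1},\qquad |(D_k^\pm)'(z)|\asymp|z-\sigma|^{-1}\quad(k\ge1).
\end{equation}
As $R$ is large, these derivatives exceed $10$ on the petals.

There are $j_0$ and a small $r>0$ with the following property. If $|z|\le2r$ and $f_k^q(z)\neq z$, then some iterate $f_k^j(z)$, $j\le j_0$, has the form $\tau^\pm(\xi)$ with $2R\le|\Re\xi|\le3/(5\alpha_k)$. Indeed, $z$ has a coordinate $\xi$ with $|\Re\xi|\le1/(2\alpha_k)$ and $|\xi|$ large. Each application of $f_k$ adds about $1/q$ to $\xi$ and passes cyclically through the $q$ branches of $\tau^\pm$. We call a word $D^\pm_k\circ f_k^j$ with $j\le j_0$, applied to a point with $|z|\le 2r$, a \emph{descent}. For small $r$ its derivative exceeds $4$ and satisfies \eqref{der}.

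\section{Parabolic towers}\label{sec:towers}
In this section, until Proposition \ref{lists}, we work in $\cT$ or $\cT_*$. Let $B_k$ be the set of points whose orbits under the extended map $g_k$ enter the incoming petal. Let $O_k$ be the closure of the orbit of the critical value. Extend $D_k^+$ to a map $D_k:B_k\to\C^*$ by $D_k\circ g_k=D_k$. Extend $\tau^-\circ(L^-)^{-1}$, as far as possible, to a map $\Psi_k$ with $\Psi_k(\zeta+1)=g_k^q(\Psi_k(\zeta))$. Then
\begin{equation}\label{horn}
g_{k+1}\circ E=D_k\circ\Psi_k\quad\text{on }E^{-1}(W_{k+1}).
\end{equation}
The following facts are well known \cite{Ep,BE}; we recall the reasons.

\begin{Lm}\label{cover}
$1)$ The components of $B_k$ are simply connected. The map $D_k$ is a branched covering, ramified only over $v$, with local degrees at most $2$.

$2)$ The map $\Psi_k$ is a covering over $\C\setminus O_k$.

$3)$ As $w\to\infty$ we have $h_{k+1}(w)\sim\mu_kw$, where $\sup_k|\mu_k|<1$.
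\end{Lm}
\begin{proof}
1) The first claim follows from the maximum principle. For the second, lift a small disk far into the incoming petal and pull it back by $g_k$. An orbit contains at most one critical point.

2) Take a disk disjoint from $O_k$, and a backward orbit of one of its points which tends to $0$ in the outgoing petal. The corresponding inverse branches omit $O_k$, so they form a normal family. Hence they take the whole disk into the outgoing petal.

3) By 1) and 2), the map $D_k\circ\Psi_k\circ E^{-1}$ is a covering over $\C^*\setminus\{v\}$. Its inverse branches which fix $0$ and $\infty$ are therefore univalent on $\{|w|<|v|\}$ and $\{|w|>|v|\}$, and their images are disjoint. The product of the conformal radii of these images is $|\mu_k|$. By Lavrentiev's inequality it is less than $1$ unless the images are complementary round disks. This is excluded, since $g_{k+1}$ is not linear. The bound is uniform because $g_k\to g_*$.
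\end{proof}

Fix a large $R_1$. On $\{|w|\ge R_1/2\}$ the map $h_k$ has the flat form
\begin{equation}\label{h}
\zeta\mapsto\zeta+\omega_k+O(e^{2\pi\Im\zeta}),\qquad \Im\omega_k\ge c.
\end{equation}
So its iterates bring every point with $|w|\ge R_1$ into $\{|w|<R_1\}$, outside of $\overline{U_k'}$, and they do so with a derivative in $[1/2,2]$. By Lemma \ref{close}, the same holds in the tower $(f_k)$. Put
$$A_0=\{r\le|z|\le3\},\qquad A_k=\{r\le|w|\le R_1\}\quad\text{at all other levels}.$$

Next we define the postcritical sets of the tower. Start with the critical orbits at all levels, and apply the maps $g_k$ and $\Psi_k\circ E^{-1}$ repeatedly. Let $\Pi_k$ be the closure of the set of points obtained at level $k$. By Theorem \ref{IS}, $\Pi_k\subset\overline{U_k}$, except at the top level of $\cT$, where $\Pi_0\subset K_{p/q}$. By construction and by \eqref{horn},
\begin{equation}\label{inv}
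g_k(\Pi_k)\subset\Pi_k,\qquad\Psi_k(E^{-1}\Pi_{k+1})\subset\Pi_k,\qquad D_k(\Pi_k\cap B_k)\subset\Pi_{k+1}.
\end{equation}
Give each component of $\Omega_k=\C\setminus\Pi_k$ its hyperbolic metric. The maps $g_k$, $\Psi_k$ and $D_k$ are coverings over these sets. By \eqref{inv} and the Schwarz lemma, none of $g_k$, $\Psi_k\circ E^{-1}$, $D_k$ contracts this metric.

\begin{Lm}\label{expand}
For every $x\in A_k$, either there are words with arbitrarily large derivatives at $x$, or a regular word takes $x$ to the point $0$ of the top level of $\cT$.
\end{Lm}
\begin{proof}
Assume that the second alternative fails. Define a path starting at $x$ by the following rule. If the current point lies in the incoming petal, apply $D^+_k$. Otherwise, if it lies in $U_k'$ or at the top level, apply $g_k$. In the remaining case \emph{ascend}: iterate $h_k$ until $|w|\le R_1$, and apply a branch of $(D_{k-1}^-)^{-1}$ with $\xi$ in a fixed bounded set. In Cases 1--3 we assume that the path meets no critical point.

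\smallskip\noindent\emph{Case 1: there are infinitely many ascents.}
The branch of $(D_{k-1}^-)^{-1}$ is applied at a point $w\notin U_k'$ with $|w|\le R_1$. This point is at a definite distance from $\Pi_k$. By \eqref{inv} the whole path avoids the sets $\Pi_k$, and at such points $w$ the hyperbolic metric is at most $C$ times the flat one. It suffices to show that each ascent expands the hyperbolic metric by a definite factor.

Since $g_k$ has infinite degree, there is a point $w_k^*\in W_k\setminus\overline{U_k'}$ with $g_k(w_k^*)=v$. By \eqref{horn}, it has a lift $\zeta_k^*$ with $\Psi_{k-1}(\zeta_k^*)\in O_{k-1}$. As $g_k\to g_*$, the points $\zeta_k^*$ can be chosen in a bounded set. The lift $\zeta$ of $w$ used in the ascent is joined to $\zeta_k^*$ by a path of bounded length in $E^{-1}(\C\setminus U_k')$. Thus $\zeta$ is at a bounded hyperbolic distance in $E^{-1}(\Omega_k)$ from a point which is not in the subset $\Psi_{k-1}^{-1}(\Omega_{k-1})$. The Schwarz lemma gives a definite expansion.

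\smallskip\noindent\emph{Case 2: there are finitely many ascents, and the level tends to infinity.}
From some moment on, the path enters the successive levels at points $w_k\in B_k$ with $w_{k+1}=D_k(w_k)$. Let $\rho$ be the hyperbolic metric of the orbifold $\C^*$ with a cone point of order $2$ at $v$. We claim that
\begin{equation}\label{orb}
D_k^*\rho\ge\kappa\rho\quad\text{on }B_k,\qquad\text{with }\kappa>1\text{ independent of }k.
\end{equation}
On a component $B$ of $B_k$, the metric $D_k^*\rho$ is the hyperbolic metric with cone points at the non-critical $D_k$-preimages of $v$. The point $v$ is one of these if $v\in B$. Since $B\subset\C^*$ is simply connected, it omits a point of the unit circle. The Schwarz lemma for orbifolds then gives \eqref{orb} on any fixed compact subset of $\C^*$. Near $0$ and $\infty$, Koebe's theorem gives $D_k^*\rho\ge|dw|/(2|w|)$, whereas $\rho=o(|dw|/|w|)$. This proves the claim.

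We have $D_k(v)=v$, and \eqref{orb} gives $|D_k'(v)|\ge\kappa^2$. If $w_k=v$ for some $k$, the derivative along the path therefore tends to infinity. Otherwise, $w_k$ lies infinitely often outside of a fixed neighborhood of $v$, because the maps $D_k$ uniformly repel from $v$. There $\rho$ is at most $C$ times the flat metric, and \eqref{orb} finishes the argument.

\smallskip\noindent\emph{Case 3: the path eventually stays at one level $k$.}
It is then an orbit of $g_k$ outside of $B_k\cup\{0\}$. If it escapes to infinity at the top level, its derivative tends to infinity. Otherwise it accumulates at a point $y\notin B_k\cup\{0\}$ in the domain of $g_k$. The map $g_k$ does not contract the hyperbolic metric of the connected set $\C\setminus O_k$, and it expands this metric by a definite factor near $y$. So the derivative is again unbounded.

\smallskip\noindent\emph{Case 4: the path meets a critical point.}
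Let $\mathrm{cp}_k$ be the only critical point of $g_k$ in $U_k'$ (in $\C$ at the top level). A regular word takes $x$ to some $\mathrm{cp}_k$. The orbit in \eqref{ren} which defines $g_{k+1}(\mathrm{cp}_{k+1})$ must pass through $\mathrm{cp}_k$. Thus, locally,
$$g_{k+1}=D_k\circ g_k\circ S_k,$$
where $S_k$ is a regular word taking $\mathrm{cp}_{k+1}$ to $\mathrm{cp}_k$. Below the top level, comparison of the second derivatives gives
$$|g_{k+1}''(\mathrm{cp}_{k+1})|=|D_k'(v)|\,|g_k''(\mathrm{cp}_k)|\,|S_k'(\mathrm{cp}_{k+1})|^2 .$$
Since $|g_k''(\mathrm{cp}_k)|\asymp1$, the inverse of $S_k\circ\dots\circ S_{k+j}$ has derivative at least $c\kappa^j$ at $\mathrm{cp}_k$.
\end{proof}

\begin{Lm}\label{transport}
Every $x\in A_k$ is taken into the interior of $A_{k+1}$ by a regular word which involves only the maps $g_j$, $D_j^\pm$ with $j\le k$ and their inverses.
\end{Lm}
\begin{proof}
We first show that the \emph{extended} map $g_k$ is locally a word, involving only levels up to $k$, at every point of $W_k\setminus\{0\}$. In $\cT$ this follows from \eqref{horn} by induction on $k$.

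In $\cT_*$ we drop the indices and consider the multivalued map $A=\Psi\circ E^{-1}$. It takes $W\setminus\{0\}$ into a component $B'$ of the basin, and $B'\subset W\setminus\{0\}$. So $A$ does not expand the hyperbolic metric of $W\setminus\{0\}$. By \eqref{inv} it preserves every closed hyperbolic neighborhood $Z$ of $\Pi\setminus\{0\}$ of finite radius. The set $Z\cup\{0\}$ is compact in $W$ and $B'$ is simply connected. As in the proof of \eqref{orb}, the inclusion $B'\to W\setminus\{0\}$ contracts by a definite factor on $Z\cap B'$. Hence $A$ contracts uniformly on $Z$. Since $\Pi\subset\overline U$, for every $w$ there is $l$ such that all values of $A^l(w)$ lie in $U'$, where $g_*$ is a move. By \eqref{horn}, if $g_*$ is a word near every value of $A(y)$, then it is a word near $y$. Applying this $l$ times proves the claim.

If $x\in O_k$, then $D_k$ is a regular word at $x$ and $D_k(x)=v$. Otherwise, by Lemma \ref{cover}, $x=\Psi_k(\zeta)$ with $\Psi_k'(\zeta)\ne0$. So a regular word takes $x$ to the point $w=E(\zeta)$ of level $k+1$. If $|w|\le r$, replace $w$ by a $g_{k+1}$-preimage of modulus greater than $r$. Such a preimage exists because the degree is infinite, and it is not critical because $w\ne v$. If now $|w|\ge R_1$, iterate $h_{k+1}$. Both $g_{k+1}$ and $h_{k+1}$ are words of the required form.
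\end{proof}

We now return to the tower $(f_k)$.

\begin{Prop}\label{lists}
There are $k_0$ and $N$ with the following property. For each $k\le k_0$ there is a finite cover of $A_k$ by disks, with two words attached to each disk. For $k>k_0$ we use the disks and the words of level $k_0$, with all levels shifted by $k-k_0$. For all $k$ and all $\theta\in\cH_N(p/q)$, both words are univalent on the disk of twice the radius, with derivatives in $[1/C,C]$, and on this disk:
\begin{itemize}
\item[$1)$] the first word either has derivative greater than $4$, or it ends in $\{|z|<r\}$ at level $0$ and its composition with any descent has derivative greater than $4$;
\item[$2)$] the second word takes values in $A_{k+1}$, and involves only $f_j$, $D_j^\pm$ with $j\le k$ and their inverses.
\end{itemize}
\end{Prop}
\begin{proof}
A word which is regular at a point persists near this point under small perturbations of the tower. Apply Lemmas \ref{expand} and \ref{transport} in $\cT_*$ and choose a finite subcover. Since $g_k\to g_*$, the resulting words serve all levels $k\ge k_0$ of $\cT$. Treat the finitely many levels $k<k_0$ of $\cT$ in the same way, and apply Lemma \ref{close}. If a word ends at the point $0$ of the top level, then by \eqref{der} the derivative of the following descent is as large as we wish, provided that the disk is small and $N$ is large.
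\end{proof}

\section{Computing Julia sets in polynomial time}\label{sec:upper}
We freely use the following standard facts. Suppose that a bounded holomorphic function on a disk can be evaluated with error $\epsilon$. The discrete Fourier transform on a circle then gives a polynomial of degree $O(\log1/\epsilon)$ which approximates it within $C\epsilon$ on the disk of half the radius. Its derivatives, contour integrals and local inverses at regular points are obtained with error $C\epsilon$, in time polynomial in $\log1/\epsilon$. The finite data of Proposition \ref{lists} are built into the algorithm.

\subsection{Computing the renormalizations}
We compute Fatou coordinates by least squares. Write $L$ for $L^+$ or $L^-$. Given a dyadic point $\xi_0$, a dyadic $a\ge10$ and $m\in\N$, put
$$Q_s=\{|\Re(\xi-\xi_0)|\le sa,\ |\Im(\xi-\xi_0)|\le sma\}.$$

\begin{Lm}\label{abel}
Suppose that $L$ is defined on $Q_{10}$ and that $F$ can be evaluated there with error $\epsilon=2^{-m}$. Then $L-L(\xi_0)$ can be computed on $Q_1$ with error $(am)^C\epsilon$, in time polynomial in $m$ and $\log a$.
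\end{Lm}
\begin{proof}
Assume that $L(\xi_0)=0$. Cut $Q_3$ into $9m$ equal squares. On each square approximate $F$ within $C\epsilon$ by a polynomial of degree $O(m)$ with dyadic coefficients, and call the resulting function $\tilde F$. Among the polynomials $\Lambda$ of degree at most $Cm(m+\log a)$, minimize
$$\int_{Q_3}|\Lambda\circ\tilde F-\Lambda-1|^2+\epsilon^2\int_{Q_4}|\Lambda|^2,$$
where the integrals are taken with respect to area. This amounts to a linear system of polynomial size with rational coefficients, which we solve exactly.

There are two confocal ellipses between $Q_5$ and $Q_{10}$ whose sums of semi-axes have ratio at least $1+c/m$. By Bernstein's theorem, a polynomial of the allowed degree approximates $L$ within $\epsilon$ on $Q_5$. So the minimum is at most $(am)^C\epsilon^2$. For the minimizer $\Lambda$, the second term gives $|\Lambda|,|\Lambda'|\le(am)^C$ on $Q_{7/2}$. We may therefore replace $\tilde F$ by $F$ in the first term, and the mean value inequality gives
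$$|\Lambda\circ F-\Lambda-1|\le(am)^C\epsilon\quad\text{on }Q_2 .$$

Put $e=\Lambda\circ L^{-1}-\mathrm{id}$. Let $\xi_1\in Q_1$ and $\zeta_1=L(\xi_1)$. Let $\gamma$ be the $L$-image of the vertical segment of length $2m$ centered at $\xi_1-1/2$. Integrating over the boundary of the region between $\gamma$ and $\gamma+1$, we have
$$e'(\zeta_1)=\frac1{2\pi i}\oint\frac{\pi^2e(\zeta)}{\sin^2\pi(\zeta-\zeta_1)}\,d\zeta .$$
The two long sides together contribute at most $(am)^C\epsilon$, since the kernel is periodic and $|e(\zeta+1)-e(\zeta)|\le(am)^C\epsilon$ on $\gamma$. On the two short sides the kernel is $O(\epsilon)$. Thus $|\Lambda'-L'|\le(am)^C\epsilon$ on $Q_1$, and $\Lambda-\Lambda(\xi_0)$ is the required approximation.
\end{proof}

Put $\hat D_k^-=e^{2\pi i\alpha_{k+1}}D_k^-$. With this map in place of $D_k^-$, the composition \eqref{ren} has multiplier $1$ at the origin.

\begin{Prop}\label{compute}
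Given $2^{-m}$-approximations of $\alpha_0,\dots,\alpha_k$, the following can be computed in time polynomial in $m,k,s$, as long as the stated errors are small:
\begin{itemize}
\item[$1)$] $f_k$ on $\overline{U_k'}$, and $1/h_k(1/w)$ on $\{|w|\le2/R_1\}$, with error $m^{C(k+1)}2^{-m}$;
\item[$2)$] the flat coordinates of $D_k^+(z)$ and $\hat D_k^-(z)$, with error $2^{Cs}m^{C(k+1)}2^{-m}$, at points $z=\tau^\pm(\xi)$ such that $R\le|\Re\xi|\le2/(3\alpha_k)$ and $|Y|,|Y-\sigma|\ge2^{-s}$.
\end{itemize}
\end{Prop}
\begin{proof}
The map $f_0$ is explicit. Suppose that $f=f_k$ and $\alpha=\alpha_k$ are known with error $\epsilon=2^{-m}$. Contour integrals over a fixed circle give $\sigma$ and $u$ with error $C\epsilon$. The same accuracy holds for
$$\frac\sigma\alpha=\frac{1-e^{2\pi i\alpha}}{\alpha\,u(0)},$$
so the singularities of \eqref{tau} and \eqref{F} at $\alpha=0$ are removable. The $\alpha$-derivative of $\log\big(\alpha/(1-e^{-2\pi i\alpha\xi})\big)$ is $O(|\xi|)$ for $|\alpha\Re\xi|\le3/4$. In this range $\tau^\pm(\xi)$ and $F(\xi)$ are therefore computed with error $C|\xi|\epsilon$.

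For a point as in 2), formula \eqref{tau} gives $\xi$ with error $2^{Cs}\epsilon$. It also shows that $|\xi|\le2^{Cs}$ and $\alpha|\Im\xi|\le Cs$. Join $\pm2R$ to $\xi$ as follows: go along the real axis until the modulus is $\min(|\xi|,1/(2\alpha))$, then go vertically, and then horizontally. This path is covered by $O(s)$ overlapping rectangles $Q_1$ with $a\approx|\Re\xi_0|/100$. Lemma \ref{abel} applies to each of them and gives $L^\pm(\xi)-L^\pm(\pm2R)$ with error $2^{Cs}m^C\epsilon$.

It remains to find the additive constants. The constant for $L^+$ is read off from a bounded iterate of the critical point. Normalize $L^-$ provisionally by $L^-(-2R)=0$. Then \eqref{ren} gives a map $f_{k+1}(\lambda w)$ with $|\lambda|\asymp1$. We compute its derivative at $0$ by integrating over a small fixed circle, and this determines $\hat D_k^-$.

Given $\alpha_{k+1}$, we now know $D_k^-$. We evaluate $f_{k+1}$ and $h_{k+1}$ by \eqref{ren} on fixed finite families of circles, and store them as polynomials on finitely many disks. By Theorem \ref{IS} and Lemma \ref{close}, this uses $f_k$ only on $U_k'$, with bounded $j$ and $s$, and the circles can be chosen to depend only on $\min(k,k_0)$ if $k_0$ is large. So each level takes polynomial time and multiplies the error by at most $m^C$. The proposition follows by induction.
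\end{proof}

\subsection{An invariant distance function}
Let $G$ be the Green's function of $K=K_\theta$. Put $\delta_0=G/|\nabla G|$ outside of $K$, and $\delta_0=0$ on $K$. By Koebe's theorem, $\delta_0(z)\asymp d(z,K)$ on bounded sets. Also $\delta_0\circ f_0=|f_0'|\delta_0$. Define $\delta_{k+1}$ inductively by
$$\delta_{k+1}\circ D_k^+=|(D_k^+)'|\,\delta_k.$$
This is consistent because the fibers of $D_k^+$ are orbit segments, and by \eqref{ren} we have $\delta_{k+1}\circ f_{k+1}=|f_{k+1}'|\delta_{k+1}$. Thus, omitting the indices,
\begin{equation}\label{delta}
\delta(T(x))=|T'(x)|\,\delta(x)\qquad\text{for every word }T.
\end{equation}

\begin{Lm}\label{dense}
We have $\delta_k\le C$ for $k\ge1$. At any level, if $|z|\le2r$ and $\min(|Y|,|Y-\sigma|)\le4^{-qn}$, then $\delta_k(z)\le C2^{-n}$.
\end{Lm}
\begin{proof}
At level $0$ write $z\sim z'$ if $f_0^a(z)=f_0^b(z')\in\{|z|\le2\}$ for some $a,b\ge0$. This is an equivalence relation on $\{|z|\le2\}$. We claim that
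\begin{equation}\label{ret}
z\sim z',\ z\ne z'\quad\Longrightarrow\quad\delta_0(z)\le C|z-z'|.
\end{equation}
Suppose that $|z-z'|\le\epsilon\,d(z,K)$ with a small $\epsilon$. On the disk of radius $d(z,K)$ about $z$, let $\psi$ be a logarithm of the B\"ottcher coordinate. It is univalent and $\Re\psi=G>0$, so $|\psi(z)-\psi(z')|\le C\epsilon G(z)$. Since $2^aG(z)=2^bG(z')$, we get $a=b$. Then $2^a(\psi(z)-\psi(z'))$ lies in $2\pi i\Z$ and has modulus at most $C\epsilon\,G(f_0^a(z))<1$. Hence $z=z'$, which proves \eqref{ret}.

Call two points of level $k+1$ equivalent if their $D_k^+$-preimages are. By induction, $f_k(w)\sim w$ on $U_k'$. Let $\zeta,\zeta'\in\C$ be flat coordinates of equivalent points of level $k$, with $0<|\zeta-\zeta'|\le1$. A branch of $(D^+_{k-1})^{-1}\circ E$ is univalent on the disk of radius $2$ about $\zeta$, and it contracts by a factor of at least $10$. So we can continue to level $0$, and obtain a word $\chi$ which is univalent on this disk. By \eqref{delta}, \eqref{ret} and Koebe's theorem,
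$$\delta_k(\zeta)=\frac{\delta_0(\chi(\zeta))}{|\chi'(\zeta)|}\le C\,\frac{|\chi(\zeta)-\chi(\zeta')|}{|\chi'(\zeta)|}\le C|\zeta-\zeta'|.$$
Taking $\zeta'=\zeta+1$ proves the first statement.

For the second one it suffices to find an iterate of $z$ within $C2^{-n}$ of $z$, in the metric of the level. (Points where this iterate equals $z$ are isolated, and $\delta_k$ is continuous.) At level $0$ take $f_0^q(z)$. At level $k\ge1$ we have $Y=z$. If $|z-\sigma|\le4^{-n}$, take $f_k(z)$. If $|z|\le4^{-n}$, choose $1\le j\le2^n$ with $d(j\alpha_k,\Z)\le2^{-n}$. The flat distance from $z$ to $f_k^j(z)$ is at most $2^{-n}+Cj|z|\le C2^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
We describe a test which, for a dyadic point $z$ with $|z|\le4$, reports one of two true statements:
$$\text{\emph{near}: }d(z,K)\le C2^{-n},\qquad\text{\emph{far}: }d(z,K)\ge2^{-n}/C.$$
This is enough. To process a pixel of resolution $n$, run the test, with $n$ increased by a large constant, on a fine grid in the disk of radius $3\cdot2^{-n-3}$ about the pixel. Answer $1$ if some grid point is near. A grid with a bounded number of points suffices.

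The test builds a word $T$, and keeps $x=T(z)$ and $\Gamma=|T'(z)|$. Initially $T=\mathrm{id}$. It repeats the following \emph{round}.
\begin{enumerate}
\item If $\Gamma\ge2^n$, report \emph{near}. Otherwise, if $x$ is at level $0$ and $|x|\ge3$, report \emph{far}.
\item If $x\in A_k$, apply the first word of Proposition \ref{lists}. If its derivative exceeds $4$, go to step 4.
\item Now $|x|\le2r$. If $\min(|Y|,|Y-\sigma|)\le4^{-qn}$, report \emph{near}. Otherwise apply a descent with $R\le|\Re\xi|\le2/(3\alpha_k)$.
\item If $x$ is at a level $k\ge1$ and $|x|>R_1$, iterate $h_k$ until $|x|\le R_1$.
\end{enumerate}
All the thresholds leave room for error, so approximate comparisons suffice to choose a step which is legal for the exact point.

A completed round at least doubles $\Gamma$. Hence there are at most $n+C$ rounds, and the levels do not exceed $Cn$. We always have $\Gamma\ge c$, and $\delta_0(z)=\delta(x)/\Gamma$ by \eqref{delta}. At level $0$ the point $x$ stays bounded, and $\delta_0(x)\asymp1$ when \emph{far} is reported. Together with Lemma \ref{dense}, this shows that the reports are true.

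We carry out the computation by Proposition \ref{compute}, with $s=O(n)$ and a precision $m$ chosen below. Only step 4 may involve too many moves, since $x$ may have a flat coordinate with $\Im\zeta$ as low as $-2^{Cn}$. By \eqref{h}, as long as the orbit stays below the height $-m$, we may replace $h_k^j(\zeta)$ by $\zeta+j\omega_k$, with a total error $O(2^{-m})$. We make this jump at once, and then perform the remaining $O(m)$ iterations one by one.

Thus a round takes time polynomial in $m$ and $n$, and is evaluated with error $2^{Cn}m^{Cn}2^{-m}$. By \eqref{der}, its word is defined and has derivative at most $2^{Cn}$ on a disk of radius $2^{-Cn}$ about $x$. So the accumulated error is at most $2^{Cn^2}m^{Cn}2^{-m}$. If $m$ is a large multiple of $n^2$, this error is negligible, and difference quotients give $\Gamma$ up to a factor of $2$.
\end{proof}

\section{Constructing Cremer Julia sets of prescribed complexity}\label{sec:lower}
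Choose $p/q\in I$ with $q\ge3$, and take $N$ so large that $\cH_N(p/q)\subset I$. Replacing $t$ by a larger function, we may assume that it is non-decreasing and that $t(n)\ge n$. If $t$ is computable, we may also assume that it is time-constructible.

Fix a large integer $\ell$ with $2^\ell\ge N$. The constants $C,c$ do not depend on $\ell$. To a sequence of integers $1\le b_i\le2\ell i+2$ we associate the parameter $\theta\in\cH_N(p/q)$ with
$$a_{2i-1}=2^{e_i},\qquad a_{2i}=2^{\ell i}b_i,\qquad e_i=d_i+t(2\ell(i+1))+\ell .$$
Here $d_i$ is the denominator of $\theta_i=[c_1,\dots,c_s,a_1,\dots,a_{2i-2}]$. Since $e_i\ge d_i$, condition \eqref{brjuno} holds and $\theta$ is Cremer. Also $e_{i+1}\ge2^{e_i}$ and $|\theta-\theta_i|<2^{-e_i}$. The huge entry $a_{2i-1}$ hides $b_i$ from the oracle. The next statement shows that $b_i$ is nevertheless visible in the picture.

\begin{Prop}\label{separate}
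Let $i$ be large and $2\ell i\le n<2\ell(i+1)$. Fix $b_1,\dots,b_{i-1}$ and two distinct values $b,b'$ of $b_i$. There is a bounded set of pixels of resolution $n$, and a rule which takes any list of answers at these pixels and rejects one of $b,b'$. If $b_i$ has the rejected value, then the list contains a wrong answer for $J_\theta$, whatever $b_{i+1},b_{i+2},\dots$ are. If $t$ is time-constructible, the pixels are found and the rule is applied in time polynomial in $i$.
\end{Prop}
\begin{proof}
Let $\theta$ and $\tilde\theta$ be any parameters with $b_i=b$ and $b_i=b'$, respectively. We mark the objects which belong to $\tilde\theta$ with a tilde. Put $k=2i-2$ and $\eta=\alpha_{k+1}-\tilde\alpha_{k+1}$. Then
$$|\alpha_j-\tilde\alpha_j|\le2^{-e_i}\quad(j\le k),\qquad \frac{2^{-\ell i}}{2(2\ell i+2)^2}\le|\eta|\le2^{-\ell i}.$$
Call an error \emph{negligible} if it is $O(2^{-i^2})$. Apply Proposition \ref{compute} with $m=i^3$. The same input serves both $\theta$ and $\tilde\theta$. Hence the maps $D_j^\pm$ for $j<k$, and also $D_k^+$ and $\hat D_k^-$, differ negligibly for the two parameters on fixed compact sets. This remains true for compositions of $O(i)$ such maps and their inverses with bounded derivatives.

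\smallskip\noindent\emph{Step 1: a spiral at level $k+1$.}
The fixed point $\beta=1-e^{2\pi i\theta}\in A_0$ is repelling, with the non-real multiplier $\nu=2-e^{2\pi i\theta}$. In a linearizing coordinate at $\beta$ the following holds:
\begin{equation}\label{spiral}
\text{for every small }y\ne0\text{ there is }\lambda\in[1,1/c]\text{ with }d(\lambda y,K_\theta)\ge c|y|.
\end{equation}
Indeed, for the parameter $p/q$ the external ray of angle $0$ lands at $\beta$. It contains an arc from a point $y_0$ to $\nu y_0$. For nearby parameters a fixed neighborhood of this arc stays in the basin of infinity, and it contains such an arc for the new multiplier. The images of the arc under multiplication by $\nu^{-j}$ form a curve whose argument changes by the same nonzero amount along each piece. So this curve crosses every half-line from $0$ in every small round annulus of a fixed large modulus. Its points $y'$ are at distance at least $c|y'|$ from $K_\theta$, and \eqref{spiral} follows.

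Starting at $\beta$, apply the second words of Proposition \ref{lists} at the levels $0,\dots,k$. Their composition $T$ is univalent on a disk of radius $C^{-i}$ about $\beta$, and $C^{-i}\le|T'|\le C^i$ there. Let $x$ be a flat coordinate of $T(\beta)\in A_{k+1}$, with $|\Re x|\le 1$.

Since $\ell$ is large, $|\eta|$ is much smaller than $C^{-i}$. By Koebe's theorem, $T^{-1}$ is almost a similarity on the disk of radius $C|\eta|$ about $x$. Thus, in the linearizing coordinate, $T^{-1}(x+j\eta)=jy_1+o(|y_1|)$ for bounded $j$, where $|y_1|=|\eta|/|T'(\beta)|$. Apply \eqref{spiral} to $y=4y_1/c$, and let $j$ be the integer nearest to $4\lambda/c$. By \eqref{delta} we obtain, with a constant $j_1$,
\begin{equation}\label{gap}
\delta_{k+1}(x)=0,\qquad\delta_{k+1}(x+j\eta)\ge c|\eta|\quad\text{for some }1\le j\le j_1 .
\end{equation}

\smallskip\noindent\emph{Step 2: two copies of the spiral at level $0$.}
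Fix a large integer $\rho$, and let $\Delta=\{|\zeta|<\rho\}$. Choose the additive constants of the $L_j^\pm$ to be bounded, and consistent for $\theta$ and $\tilde\theta$. Put
$$\iota_j^\pm(\zeta)=\tau_j^\pm\big((L_j^\pm)^{-1}(\zeta\pm10\rho)\big),\qquad\zeta\in\Delta .$$
These maps are univalent branches of $(D_j^\pm)^{-1}\circ E$, with derivatives in $[c,1]$. For $j\ge1$ their values have modulus comparable to $1/\rho$, with constants independent of $\rho$. So the flat coordinates of these values can be chosen of size $O(\log\rho)$, and then $\iota_j^\pm(\Delta)\subset\frac12\Delta$. Put
$$\chi^\pm=\iota_0^+\circ\dots\circ\iota_{k-1}^+\circ\iota_k^\pm .$$
Koebe's theorem for $\iota_0^+\circ\dots\circ\iota_{k-1}^+$ gives $|(\chi^+)'|\asymp|(\chi^-)'|\ge C^{-i}$ on $\Delta$. In flat coordinates $D_k^-=\hat D_k^-+\alpha_{k+1}$. Hence, up to negligible errors,
\begin{equation}\label{shift}
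\tilde\chi^+(\zeta)=\chi^+(\zeta),\qquad\tilde\chi^-(\zeta)=\chi^-(\zeta+\eta)\qquad(\zeta\in\tfrac12\Delta).
\end{equation}
Define the points $z_0,\dots,z_{2j_1}$ by
$$z_{2j}=\chi^+(x+j\eta),\qquad z_{2j-1}=\chi^-(x+j\eta).$$
By \eqref{delta}, \eqref{gap} and \eqref{shift} we have:
\begin{itemize}
\item[$a)$] $z_0\in K_\theta$, and $d(z_{2j},K_\theta)\ge C^{-i}|\eta|$ for some $j$;
\item[$b)$] $d(z_{2j},K_\theta)\le C\,d(z_{2j-1},K_\theta)$;
\item[$c)$] $d(z_{2j+1},K_{\tilde\theta})\le C\,d(z_{2j},K_{\tilde\theta})+O(2^{-i^2})$.
\end{itemize}
The construction uses only $\alpha_0,\dots,\alpha_{k+1}$ and $\eta$. The entries $b_{i+1},b_{i+2},\dots$ change these numbers by at most $2^{1-e_{i+1}}$. So, up to a negligible error, the points $z_l$ can be taken to be the same for all continuations. If $t$ is time-constructible, Proposition \ref{compute} computes them in time polynomial in $i$.

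\smallskip\noindent\emph{Step 3: the rule.}
Fix a large constant $C_1$. Take the pixels within $C_1^{l+1}2^{-n}$ of the computed point $z_l$, for all $l$. Say that $z_l$ is \emph{marked} if one of its pixels has the answer $1$.

Suppose that the answers are correct for $K_\theta$. By $a)$, the point $z_0$ is marked. Not all points are marked, because $C^{-i}|\eta|$ is much larger than $2^{-2\ell i}\ge2^{-n}$. By $b)$, if $z_{2j-1}$ is marked, then so is $z_{2j}$. Hence there is a first unmarked point, and its index is odd.

Suppose instead that the answers are correct for $K_{\tilde\theta}$. By $c)$, if $z_{2j}$ is marked, then so is $z_{2j+1}$. So the first unmarked point, if there is one, has an even index.

We therefore reject $b'$ if the first unmarked point has an odd index, and we reject $b$ in all other cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi(m)$ be the number $\theta_j$ rounded to $m+2$ binary digits, where $j$ is the least index with $e_j\ge m+2$. This is an oracle for $\theta$. Enumerate the oracle TMs effectively as $M_1,M_2,\dots$. Put $b_i=1$ for the finitely many $i$ to which Proposition \ref{separate} does not apply.

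At \emph{stage $i$} we choose $b_i$, given $b_1,\dots,b_{i-1}$. Let $j\le i$ and $2\ell i\le n<2\ell(i+1)$. In $t(n)$ steps the machine $M_j$ can read $\phi(m)$ only for $m\le t(n)\le e_i-2$. These values depend only on $b_1,\dots,b_{i-1}$. So the behavior of $M_j^\phi$ at resolution $n$ during this time is already determined.

Apply Proposition \ref{separate} to the answers of $M_j^\phi$ repeatedly, each time to two values of $b_i$ which have not yet been rejected. If the machine does not answer in time at one of the required pixels, it fails for all values of $b_i$. In any case, at most one value survives for the pair $(j,n)$. There are $2\ell i$ such pairs and $2\ell i+2$ values. So at least two values are rejected for all the pairs, and we let $b_i$ be any of them.

The possible choices give a set $S_t\subset I$ of Cremer parameters of the cardinality of the continuum. For $\theta\in S_t$, the machine $M_j^\phi$ fails at every resolution $n\ge2\ell\max(j,i_0)$, where $i_0$ is the first stage.

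Suppose now that $t$ is time-constructible, and always choose the least admissible $b_i$. Stage $i$ simulates polynomially many computations of length at most $t(2\ell(i+1))$. It uses the numbers $e_j$ and $a_j$ only after truncation to the precision at hand. So it takes time polynomial in $t(2\ell(i+1))$.

To compute $\phi(m)$, run the stages $i=1,2,\dots$ as long as $e_i<m+2$. This condition can be checked in time polynomial in $m$. Each stage which is run takes time polynomial in $m$, because $t(2\ell(i+1))\le e_i$. This proves $1)$.

To compute $J_\theta=K_\theta$ at resolution $n$, run the first $Cn$ stages. Since $e_i$ grows faster than exponentially, they determine $\alpha_0,\dots,\alpha_{Cn}$ within $2^{-Cn^2}$. Then apply Theorem \ref{upper}. For a suitable $C'$ the total time is at most $t(C'n)^{C'}$. This proves $2)$ and completes the proof of Theorem \ref{main}.
\end{proof}

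\end{document}
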